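# Partially Dynamic Width-Independent Algorithms for Positive Semidefinite Programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider positive semidefinite programs whose constraints change over time, and ask for a $(1+\varepsilon)$-approximate solution after every change. Fast algorithms were known for linear programs and for semidefinite programs with a single constraint.

We give an algorithm for any number of constraints. When constraints are inserted and their matrices decrease in the Loewner order, its total time against an oblivious adversary is almost linear in the size of the updates. When constraints are only inserted, or only deleted, the total time is nearly linear.

## 1 Introduction

Semidefinite programs (SDPs) are often posed on data that keeps changing. New requirements are added, and the records behind old ones are withdrawn. For positive SDPs, in which every matrix is positive semidefinite (PSD), width-independent algorithms find a $(1+\varepsilon)$-approximation in nearly-linear time [PTZ16, ALO16]. Running one of them after every change costs that much per change. A dynamic algorithm should spend about that much on the whole sequence.

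For positive linear programs (LPs), this has been achieved when all changes go in one direction [BKS23]. Adil and Saranurak [AS25] took the first step for SDPs. They maintain the top eigenvalue of a decreasing PSD matrix, which is a positive SDP with one constraint, and leave programs with many constraints open.

We solve this problem with subpolynomial amortized update time. For nonzero $d\times d$ PSD matrices $A_i$, the primal and dual programs are

$$
\min\{\operatorname{Tr}Y:\ A_i\bullet Y\ge 1\ \ \forall i,\ Y\succeq0\},
\qquad
\max\Big\{\|x\|_1:\ \sum_i x_iA_i\preceq I,\ x\ge0\Big\}. \tag{1}
$$

Positive right-hand sides and a fixed positive diagonal cost matrix can be absorbed by rescaling. The program starts empty and receives *restricting updates* of three kinds:

- insert a new constraint;
- replace $A_i$ by $A_i-D$, where $D\succeq0$ and the result is nonzero and PSD;
- replace $A_i$ by $\gamma A_i$, where $0<\gamma<1$.

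A matrix is supplied by its nonzero entries, or as $QQ^\top$ by the nonzero entries of $Q$. The *size* of an update is the number of entries supplied, and a scaling has size 1.

Let $n\ge2$ bound the number of constraints, and let $N\ge n$ bound $d$ plus the total size of the updates. Let $\kappa$ bound the ratio between the largest and smallest traces that constraint matrices ever have. These bounds are given in advance. We put $\ell=\ln(N\kappa/\varepsilon)$, and $\tilde O$ hides powers of $\ell$.

**Theorem 1.1 (Main Theorem).** *Let $0<\varepsilon\le1/10$. There is a randomized algorithm with the following guarantee for every sequence of restricting updates fixed in advance. With high probability, after each update it holds feasible solutions $Y$ and $x$ of (1) with $\operatorname{Tr}Y\le(1+\varepsilon)\|x\|_1$, and its total time is*

$$\tilde O(\varepsilon^{-7}N)\cdot 2^{O(\sqrt{\log n\,\log \ell})}.$$

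*If all updates are insertions, the total time can be made $\tilde O(\varepsilon^{-7}N)$.*

For constant $\varepsilon$ and polynomially bounded $\kappa$, the first bound is $N^{1+o(1)}$, while reading the updates takes linear time. The primal solution is stored as $cI+FF^\top$, where $F$ has $\tilde O(\varepsilon^{-2})$ columns.

As an example, let $A_i$ be the sum of $vv^\top$ over the $i$-th group of data points $v$. Then (1) is the usual relaxation of finding one direction that captures much of every group's variance. Our updates add groups and erase points.

We also treat the removal of constraints.

**Theorem 1.2.** *Suppose constraints are deleted one at a time from a program of size at most $N$, by an adversary who may see all outputs. While the program is nonempty, solutions as in Theorem 1.1 can be maintained with high probability in total time $\tilde O(\varepsilon^{-11}N)$.*

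### 1.1 Related Work

Width-independent algorithms begin with the work of Luby and Nisan [LN93] and Young [You01] on positive LPs. Jain and Yao [JY11] gave the first one for positive SDPs. Peng, Tangwongsan and Zhang [PTZ16], and Allen-Zhu, Lee and Orecchia [ALO16], obtained nearly-linear work using matrix multiplicative weights [AK07]. All of these algorithms are static.

Bhattacharya, Kiss and Saranurak [BKS23] made multiplicative weights dynamic for packing and covering LPs, with polylogarithmic amortized update time. Their method repairs a violated constraint by increasing the weights on its support. This is a local operation, and it lowers no other weight. Neither property holds for matrix exponentials. The same failure of monotonicity affects the analysis of mixed SDPs, as the erratum to [JLLPT20] explains.

The algorithm of [AS25] is a dynamic power method. It handles the updates $A\leftarrow A-vv^\top$ in polylogarithmic amortized time per nonzero entry, against an oblivious adversary. Its authors also give evidence that adaptive adversaries are harder. To our knowledge, no update time subpolynomial in the program size was known for (1) in general, even for insertions alone. Online SDP algorithms [EKN16, NTU26] address a different question, the loss in objective value caused by irrevocable decisions.

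Our starting point is the update rule and spectrum argument of [PTZ16]. The stack of levels in Section 3 follows the logarithmic method of Bentley and Saxe [BS80]. Driving multiplicative weights by a crude oracle, as in Section 4, is a familiar idea from fractional packing [PST95]. Section 6 adapts the congestion balancing of Bernstein, Probst Gutenberg and Saranurak [BPS20].

### 1.2 Overview

**Intuition.** The algorithm of [PTZ16] keeps dual weights $x$ and a density matrix $P$ proportional to $\exp(\sum_i x_iA_i)$. It multiplies $x_i$ by $1+\alpha$ whenever $A_i\bullet P$ is small. Each step is a small multiple of the current sum. Hence a bound on the spectrum of the sum makes the next step small, and a small step preserves the bound. It follows that no weight is raised more than $R=\operatorname{polylog}(nd)$ times.

In [PTZ16], this fact limits the number of rounds. We use it as a budget for each constraint, and we show that it survives when the matrices shrink between rounds.

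Recomputing an exponential is too expensive to do after each update, so we postpone it. A *level* keeps its densities fixed and passes the constraints they no longer satisfy to the next level, which solves a smaller program. Once many constraints have been passed down, the level raises all their weights together and recomputes. The budget limits both how often this happens and how often any one constraint is passed down.

The sum of the levels is feasible, but its trace may be too large by a polylogarithmic factor. An outer loop removes this factor by using the levels only to patch the constraints that a single density misses. Either the patch is cheap, or the missed constraints support a dual solution that gives the outer loop a substantial step.

**Running Time.** With $L$ levels, each level is rebuilt $\tilde O(n^{1/L})$ times before it is discarded. A constraint takes part in at most $(R+1)^{L-1}$ lifetimes of any level, and in no more lifetimes than it has updates. The two bounds of Theorem 1.1 come from two choices of $L$.

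## 2 Background and Notation

We count unit-cost real arithmetic operations and Gaussian samples. "With high probability" means with probability $1-e^{-c\ell}$, for any desired constant $c$.

Let $u_i$ be the number of updates to constraint $i$, including its insertion, and let $s_i$ be their total size. We store $A_i$ as a scalar times a linear combination of the supplied matrices. Thus $A_i$ involves $O(s_i)$ coordinates and can be applied to a vector in $O(s_i)$ time.

### 2.1 Linear Algebraic Notation

**Potentials and Densities.** We write $A\bullet B=\operatorname{Tr}(AB)$ and $K=1+\ln d$. For $\Psi\succeq0$, define

$$\Phi(\Psi)=\ln\operatorname{Tr}e^{\Psi},\qquad P(\Psi)=e^{\Psi}/\operatorname{Tr}e^{\Psi}.$$

Then $\Phi(0)=\ln d$ and $\Psi\preceq\Phi(\Psi)I$. The next lemma is the basic step of [AK07], stated so that the matrices may also shrink.

**Lemma 2.1.** *Let $0<\eta\le1$ and $0\preceq\Delta\preceq\eta I$. If $0\preceq\Psi'\preceq\Psi+\Delta$, then*

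$$\Phi(\Psi')\le\Phi(\Psi)+(1+\eta)\,\Delta\bullet P(\Psi).$$

*Proof.* Each ordered eigenvalue is monotone in the Loewner order, so $\operatorname{Tr}e^{\Psi'}\le\operatorname{Tr}e^{\Psi+\Delta}$. The Golden–Thompson inequality states that $\operatorname{Tr}e^{\Psi+\Delta}\le\operatorname{Tr}(e^\Psi e^\Delta)$. Now use $e^\Delta\preceq I+(1+\eta)\Delta$ and $\ln(1+t)\le t$. ∎

**Sketches.** Suppose $\Psi$ vanishes outside $U\times U$, where $U\subseteq[d]$. Let $P_U$ be $P(\Psi)$ with the rows and columns outside $U$ set to zero. A matrix $\tilde P=GG^\top$ is an *$\eta$-accurate sketch* of $(\Psi,U)$ if

$$|M\bullet\tilde P-M\bullet P_U|\le\eta\,M\bullet P_U$$

whenever $M$ is the identity or a matrix that some constraint holds at some time, past or future. The same inequality then holds for positive multiples of these matrices.

An accurate sketch has trace at most $1+\eta$. Outside $U$, the matrix $P(\Psi)$ is a multiple of the identity with entries at most $1/d$. Therefore

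$$M\bullet P(\Psi)\le\frac{M\bullet\tilde P}{1-\eta}+\frac{\operatorname{Tr}M}{d}, \tag{2}$$

and the last term can be dropped if $U=[d]$.

Sections 3 and 4 assume that all sketches are accurate. Section 5 constructs the sketches and justifies the assumption.

### 2.2 Reduction to a Decision Version

A feasible dual solution stays feasible under restricting updates, with weight zero on new constraints. It therefore suffices to solve the following problem.

> **Dynamic $\varepsilon$-Decision Problem.** After each update, either hold a feasible $Y$ with $\operatorname{Tr}Y\le1+2\varepsilon$, or stop and return a feasible $x$ with $\|x\|_1=1/(1+4\varepsilon)$.

**Lemma 2.2.** *Feasible solutions with $\operatorname{Tr}Y\le(1+9\varepsilon)\|x\|_1$ can be maintained using $O(\ell/\varepsilon)$ runs of the decision problem.*

*Proof.* After the first insertion, set $\tau=\tau_0=1/\operatorname{Tr}A_1$ and store the feasible dual solution $\tau_0e_1$. Run the decision problem on the matrices $\tau A_i$, and output $\tau$ times its primal solution. If the run stops, store $\tau$ times its dual solution, multiply $\tau$ by $1+\varepsilon$, and start a new run by inserting the current constraints.

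The stored dual solution always has value at least $\tau/((1+\varepsilon)(1+4\varepsilon))$. The ratio is thus at most $(1+\varepsilon)(1+2\varepsilon)(1+4\varepsilon)\le1+9\varepsilon$.

The matrix $I/\min_i\operatorname{Tr}A_i$ is feasible, so the optimum never exceeds $d\kappa\tau_0$. By weak duality, a run can stop only if $\tau\le(1+4\varepsilon)d\kappa\tau_0$. This bounds the number of runs. ∎

## 3 Maintaining a Rough Solution

This section solves the decision problem with a polylogarithmic gap. Set

$$\alpha=\frac1{7K},\qquad R=\lceil14K\ln(1+ndK)\rceil=O(\ell^2).$$

**Theorem 3.1.** *Let $1\le L\le\lceil\log_2n\rceil$ be an integer, and let $\rho=1+2L(R+1)$. After each update, the algorithm `roughPSDP` either holds a feasible $Y$ with $\operatorname{Tr}Y\le\rho$, or stops and returns a feasible $x$ with $\|x\|_1=1/7$. Its total time is*

$$T_L=\tilde O\Big(n^{1/L}\sum_i s_i\min\{u_i,(R+1)^{L-1}\}\Big).$$

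Put $B=\lceil n^{1/L}\rceil$ and $n_j=B^{L+1-j}$, so that $n_1\ge n$ and $n_{L+1}=1$. Level $j\in[L]$ stores weights $x^j$ and a matrix $Y_j$, both initially zero. These define nested sets

$$S_1=\{i:\operatorname{Tr}A_i<d\},\qquad S_{j+1}=\{i\in S_j:A_i\bullet Y_j<1\}.$$

**Algorithm 3.1** (`roughPSDP`), executed after each update.

1. Bring the sets $S_1,\dots,S_{L+1}$ up to date.
2. If $|S_{j+1}|<n_{j+1}$ for all $j\in[L]$, go to line 9. Otherwise take the least $j$ for which this fails, and *rebuild* level $j$ by lines 3–8.
3. Set $V\leftarrow S_{j+1}$, and then $Y_j\leftarrow0$.
4. *Raise* every $i\in V$: set $x^j_i\leftarrow x^j_i+\alpha\big(x^j_i+\frac1{nd}\big)$.
5. If $\|x^j\|_1\ge K$, stop and return $x^j/(7\|x^j\|_1)$.
6. Add to $Y_j$ a fresh $\frac12$-accurate sketch of $\big(\sum_{i\in S_j}x^j_iA_i,\ U\big)$. Here $U$ is the set of coordinates occurring in the descriptions of the constraints in $S_j$.
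7. Set $V\leftarrow\{i\in S_j:A_i\bullet Y_j<1\}$. If $V\ne\emptyset$, go to line 4.
8. For every $j'>j$, reset $x^{j'}$ and $Y_{j'}$ to zero. Set $S_{j+1},\dots,S_{L+1}$ to $\emptyset$.
9. Output $Y=I/d+\sum_jY_j$.

A rebuild discards the level's old matrix but keeps its weights. The weights record how much of each constraint's budget has been spent.

An *epoch* of level $j$ is a period between resets of that level, so level 1 has a single epoch. During an epoch of level $j$, the matrices $Y_1,\dots,Y_{j-1}$ are fixed and the $A_i$ only decrease. Hence $S_j$ only grows.

In line 1, each set gains at most the updated constraint. By induction and the choice of $j$ in line 2, we have $|S_j|\le n_j$ throughout. Likewise, whenever line 9 is reached, $|S_{j+1}|<n_{j+1}$ for all $j$. In particular, $S_{L+1}$ is then empty.

### Bounding the Spectrum

**Lemma 3.2 (Spectrum Bound).** *After every execution of line 4,*

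$$\Phi\Big(\sum_i x^j_iA_i\Big)\le\ln d+6\|x^j\|_1.$$

Fix one execution of line 4. Let $x$ be the weights just before it, let $\delta$ be their increment, and put $\Delta=\sum_i\delta_iA_i$. Let $\tilde P$ be the most recent sketch in the current epoch of this level, and let $\Psi$ be the matrix it was drawn from. If there is none, take $\Psi=\tilde P=0$ and $U=\emptyset$.

The matrix $\Psi$ was formed from the same weights $x$ and from earlier versions of the constraints. Thus

$$\sum_i x_iA_i\preceq\Psi. \tag{3}$$

The lemma rests on two claims, whose proofs we defer briefly.

**Claim 3.3.** *If $\Phi(\Psi)\le\ln d+6\|x\|_1$, then $\Delta\preceq I$.*

**Claim 3.4.** $\Delta\bullet P(\Psi)\le3\|\delta\|_1$.

*Proof of Lemma 3.2.* We use induction over the executions of line 4 in an epoch. The hypothesis of Claim 3.3 holds for the first execution because $\Psi=0$. For later ones it is the induction hypothesis. Hence $\Delta\preceq I$.

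By (3), the new sum is at most $\Psi+\Delta$. Lemma 2.1 with $\eta=1$, together with Claim 3.4, bounds its potential by

$$\Phi(\Psi)+6\|\delta\|_1\le\ln d+6\|x+\delta\|_1. \qquad ∎$$

*Proof of Claim 3.3.* The algorithm has not stopped, so $\|x\|_1<K$ and $\Psi\preceq(7K-1)I$. There are at most $n$ constraints in $V$, each of trace less than $d$. Using (3),

$$\Delta\preceq\alpha\Big(\Psi+\frac1{nd}\sum_{i\in V}A_i\Big)\preceq\alpha(\Psi+I)\preceq I. \qquad ∎$$

*Proof of Claim 3.4.* Whether $V$ was set in line 3 or line 7, it was defined by a value of $Y_j$ with $Y_j\succeq\tilde P$. So each $i\in V$ has $A_i\bullet\tilde P<1$ and $\operatorname{Tr}A_i<d$. By (2), $A_i\bullet P(\Psi)\le2+1$. Multiply by $\delta_i$ and sum. ∎

### Bounding the Work

**Lemma 3.5.** *Within one epoch of level $j$:*

*(a) each constraint is raised at most $R$ times;*

*(b) each rebuild executes line 4 at most $R+1$ times;*

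*(c) there are at most $RB$ rebuilds.*

*Proof.* (a) After $r$ raises, the weight is $((1+\alpha)^r-1)/(nd)$. Since $(1+\alpha)^R\ge e^{\alpha R/2}\ge1+ndK$, an $R$-th raise makes line 5 stop the algorithm.

(b) After line 3, the matrix $Y_j$ only grows, so the sets computed in line 7 only shrink. A constraint raised in the last execution of line 4 was therefore raised in every execution except possibly the first. Now apply (a).

(c) Each rebuild begins by raising at least $n_{j+1}$ constraints. By (a), the epoch contains at most $Rn_j=RBn_{j+1}$ raises. ∎

**Lemma 3.6.** *Let $e_j(i)$ be the number of epochs of level $j$ in which $i$ belongs to $S_j$ at some time. Then $e_j(i)\le\min\{u_i,(R+1)^{j-1}\}$.*

*Proof.* Every epoch starts with $S_j$ empty, and $i$ can join $S_j$ only during one of its own updates. This gives $e_j(i)\le u_i$.

Clearly $e_1(i)\le1$. Fix an epoch of level $j$. The rebuilds of level $j$ divide it into epochs of level $j+1$. If $i$ joins $S_{j+1}$ in one of these, it stays until that epoch ends. Unless that epoch is the last, it ends with a rebuild of level $j$, which raises $i$. By Lemma 3.5(a), this happens at most $R$ times. Since $S_{j+1}\subseteq S_j$, we get $e_{j+1}(i)\le(R+1)e_j(i)$. ∎

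*Proof of Theorem 3.1.* Suppose line 9 is reached. A constraint outside $S_1$ is satisfied by $I/d$. Every other constraint lies in $S_j\setminus S_{j+1}$ for some $j$ and is satisfied by $Y_j$. By Lemma 3.5(b), each $Y_j$ is a sum of at most $R+1$ sketches, each of trace at most $3/2$. So $Y$ is feasible and $\operatorname{Tr}Y\le\rho$.

If the algorithm stops, then $\|x^j\|_1\ge K$. Lemma 3.2 gives $\sum_i x_i^jA_i\preceq7\|x^j\|_1I$, so the returned vector is feasible and has norm $1/7$.

For the running time, we store $\operatorname{Tr}A_i$ for all $i$, and $A_i\bullet Y_j$ for all $i\in S_j$. Each $Y_j$ has a factor with $\tilde O(1)$ columns. Adjusting the stored numbers after an update of size $s$ therefore takes $\tilde O(s)$ time. When $i$ joins $S_j$, computing $A_i\bullet Y_j$ takes $\tilde O(s_i)$ time, and this happens $e_j(i)$ times.

The matrix sketched in line 6 has norm at most $7K$, by Lemma 3.2. By Theorem 5.1 below, one pass through lines 4–7 takes $\tilde O(\sum_{i\in S_j}s_i)$ time. By Lemma 3.5, an epoch has at most $RB(R+1)$ passes. Clearing a level costs no more than filling it. The total time is thus

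$$\tilde O\Big(B\sum_{j\le L}\sum_i e_j(i)\,s_i\Big),$$

and Lemma 3.6 gives the stated bound. ∎

## 4 Maintaining an Accurate Solution

**Theorem 4.1.** *The algorithm `accuratePSDP` solves the dynamic $\varepsilon$-decision problem in total time $\tilde O(\varepsilon^{-6}N+\varepsilon^{-3}T_L)$.*

**Algorithm 4.1** (`accuratePSDP`). Put $\sigma=\varepsilon/\rho$ and $z=0$.

1. Draw a fresh $\varepsilon$-accurate sketch $\tilde P$ of $\big(\sum_i z_iA_i,\ [d]\big)$, and start a new copy of `roughPSDP`.
2. As soon as a constraint has $A_i\bullet\tilde P<1$, insert $\sigma A_i$ into the copy. Forward its later updates, scaled accordingly.
3. While the copy has not stopped, output $\tilde P+\sigma Y_{\rm rough}$ after each update, where $Y_{\rm rough}$ is the copy's output.
4. When the copy stops and returns $x$, set $z\leftarrow z+\varepsilon\sigma x$.
5. If $\|z\|_1<K/\varepsilon$, go to line 1. Otherwise stop and return $z/((1+4\varepsilon)\|z\|_1)$.

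We call one pass through these lines a *round*.

**Lemma 4.2.** *After every execution of line 4, $\Phi(\sum_i z_iA_i)\le\ln d+(1+3\varepsilon)\|z\|_1$.*

*Proof.* Let $\Psi$ be the matrix sketched in this round, and put $\Delta=\varepsilon\sigma\sum_i x_iA_i$. Since $x$ is feasible for the matrices $\sigma A_i$, we have $\Delta\preceq\varepsilon I$. The constraints have only decreased during the round, so the new sum is at most $\Psi+\Delta$.

Every constraint in the copy still has $A_i\bullet\tilde P<1$. By (2) with $U=[d]$, it has $A_i\bullet P(\Psi)\le1/(1-\varepsilon)$. Lemma 2.1 now shows that the potential grows by at most

$$\frac{1+\varepsilon}{1-\varepsilon}\,\|\varepsilon\sigma x\|_1\le(1+3\varepsilon)\|\varepsilon\sigma x\|_1 .$$

The lemma follows by induction from $\Phi(0)=\ln d$. ∎

*Proof of Theorem 4.1.* Each constraint is satisfied either by $\tilde P$ or by $\sigma Y_{\rm rough}$. Their sum has trace at most $1+\varepsilon+\sigma\rho=1+2\varepsilon$.

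When the algorithm stops, $\ln d\le\varepsilon\|z\|_1$. Lemma 4.2 then gives $\sum_i z_iA_i\preceq(1+4\varepsilon)\|z\|_1I$, so the returned vector is feasible.

Each completed round adds $\varepsilon^2/(7\rho)$ to $\|z\|_1$. Hence there are at most $\lceil7\rho K/\varepsilon^3\rceil=\tilde O(\varepsilon^{-3})$ rounds. The matrix in line 1 has norm at most $3K/\varepsilon$, so by Theorem 5.1 its sketch takes $\tilde O(\varepsilon^{-3}N)$ time. Tracking all values $A_i\bullet\tilde P$ takes $\tilde O(\varepsilon^{-2}N)$ time per round.

The copy sees at most $u_i$ updates to constraint $i$, of total size $O(s_i)$. It therefore takes time $T_L$. ∎

The main theorem now follows.

*Proof of Theorem 1.1.* Apply Lemma 2.2 and Theorem 4.1 with $\varepsilon/9$ in place of $\varepsilon$. The total time is $\tilde O(\varepsilon^{-7}N+\varepsilon^{-4}T_L)$.

For general updates, take $L=\big\lceil\sqrt{\log_2n/\log_2(R+1)}\,\big\rceil$. Then

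$$n^{1/L}(R+1)^{L-1}\le2^{2\sqrt{\log_2n\,\log_2(R+1)}},$$

and $R=O(\ell^2)$ gives the first bound.

If all updates are insertions, then every $u_i$ equals 1. Taking $L=\lceil\log_2n\rceil$ gives $T_L=\tilde O(N)$.

The output is a multiple of $I$ plus $\tilde O(1)$ scaled sketches, so it has the stated form. Corollary 5.2 below bounds the failure probability. ∎

## 5 Sketching the Matrix Exponential

We use the Taylor approximation and random projection of [AK07, PTZ16]. Two further points matter here. The cost must depend only on the coordinates in use, and the sketch must remain accurate for later versions of the constraints.

**Theorem 5.1.** *Let $\varepsilon/9\le\eta\le1/2$ and $b\ge1$. Let $0\preceq\Psi\preceq bI$ be a combination of stored matrices of total size $s$, all supported on $U\times U$. In time $\tilde O(b\,\eta^{-2}(s+|U|))$, one can compute a matrix $G$ with $\tilde O(\eta^{-2})$ columns such that $GG^\top$ is an $\eta$-accurate sketch of $(\Psi,U)$ with high probability.**Proof.* Work on the coordinates in $U$, and write $\Psi_U$ for that block. Put $\beta=\eta/10$ and $q=\lceil\max\{e^2b,\ln(1/\beta)\}\rceil$, and let

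$$T=\sum_{r<q}\frac{(\Psi_U/2)^r}{r!}.$$

For $0\le t\le b$, the Taylor remainder of $e^t$ after $q$ terms is at most $e^t(et/q)^q\le\beta e^t$. Since $T$ is a function of $\Psi_U$, this gives

$$(1-\beta)^2e^{\Psi_U}\preceq T^2\preceq e^{\Psi_U}.$$

Let $\Pi$ be a $|U|\times k$ matrix of independent standard Gaussians, with $k=\Theta(\ell/\beta^2)$. Define

$$H=T\Pi/\sqrt k,\qquad Z=\|H\|_F^2+d-|U|,\qquad G=H/\sqrt Z .$$

Computing $G$ takes at most $qk$ products with $\Psi_U$, which gives the time bound.

Fix $M\succeq0$, and write $TM_UT=\sum_a\mu_av_av_a^\top$ with orthonormal $v_a$ and $\mu_a\ge0$. Then

$$M\bullet HH^\top=\sum_a\mu_a\|\Pi^\top v_a\|^2/k,\qquad \sum_a\mu_a=M_U\bullet T^2 .$$

By the chi-squared tail bound, each factor $\|\Pi^\top v_a\|^2/k$ lies in $[1-\beta,1+\beta]$ except with probability $2e^{-k\beta^2/8}$. When all of them do,

$$(1-\beta)^3\,M_U\bullet e^{\Psi_U}\le M\bullet HH^\top\le(1+\beta)\,M_U\bullet e^{\Psi_U}. \tag{4}$$

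The definition of accuracy involves at most $N+1$ matrices $M$. By a union bound, (4) holds for all of them with high probability.

Taking $M=I$ shows that $Z$ approximates $\operatorname{Tr}e^\Psi=\operatorname{Tr}e^{\Psi_U}+d-|U|$ within the same factors. Dividing, $M\bullet GG^\top$ lies between $(1-\beta)^4$ and $(1-\beta)^{-4}$ times $M\bullet P_U$. Both factors are in $[1-\eta,1+\eta]$. ∎

**Corollary 5.2.** *With high probability, every sketch drawn by the algorithm of Theorem 1.1 is accurate.*

*Proof.* Condition on all randomness used before a given sketch. This fixes $\Psi$ and $U$. The family of matrices $M$ is also fixed, because the updates were chosen in advance. If all earlier sketches are accurate, then Lemmas 3.2 and 4.2 supply the required bound on $\Psi$. Since $\Pi$ is fresh, Theorem 5.1 applies.

Up to the first inaccurate sketch, there are $\tilde O(\varepsilon^{-4})$ copies of `roughPSDP`. Each sees at most $N$ updates and draws at most $R+1$ sketches per update. The number of sketches is therefore $e^{O(\ell)}$, independently of $k$. A large enough constant in $k$ completes the union bound. ∎

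## 6 Deleting Constraints

Under deletions the primal solution stays feasible, and it is the dual solution that needs protection. We cap each dual variable, so that the adversary can remove only a limited amount of weight. The caps grow multiplicatively, again with a budget for each constraint.

*Proof of Theorem 1.2.* By a *solve* we mean inserting all constraints of a given program into the algorithm of Theorem 1.1, with fresh randomness. The program is fixed before the solve begins, so the guarantee holds even against an adaptive adversary.

We work in phases. A phase starts with a solve of the current program, whose primal solution $Y^0$ is output throughout the phase. Rescale the matrices so that $(1-2\varepsilon)\operatorname{Tr}Y^0=1$. The phase ends once we learn that the optimum is below 1.

In the present scale, the next phase then starts with trace less than $1+\varepsilon\le(1-\varepsilon)\operatorname{Tr}Y^0$. The optimum varies by a factor of at most $d\kappa$ overall, so there are $O(\ell/\varepsilon)$ phases.

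Within a phase, keep caps $c_i$, initially $1/n$. Repeatedly solve the program with the block-diagonal matrices $A_i\oplus c_i^{-1}e_ie_i^\top$, over the remaining constraints. Its dual solution $x$ is feasible for (1) and has $x_i\le c_i$. Let $Y$ be the first block of its primal solution, and let $w$ be the diagonal of the second block. Then

$$A_i\bullet Y+w_i/c_i\ge1,\qquad \operatorname{Tr}Y+\|w\|_1\le(1+\varepsilon)\|x\|_1 .$$

There are two cases.

1. If $\|x\|_1\ge1-3\varepsilon$, output $x$ and drop its coordinates as they are deleted. Solve again when more than $\varepsilon$ weight has been dropped.
2. Otherwise, double $c_i$ for each $i$ in $V=\{i:A_i\bullet Y<1-\varepsilon\}$, and solve again.

In case 2 we have $\operatorname{Tr}Y+\|w\|_1\le1-2\varepsilon$, and $w_i>\varepsilon c_i$ for $i\in V$. Hence $\sum_{i\in V}c_i\le1/\varepsilon$ before the doubling. In particular, each cap is doubled at most $m=1+\log_2(n/\varepsilon)$ times.

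Suppose case 2 occurs $t=\lceil m/\varepsilon\rceil$ times, and let $\bar Y$ be the average of the corresponding matrices $Y$. Every remaining constraint has

$$A_i\bullet\bar Y\ge(1-m/t)(1-\varepsilon)\ge(1-\varepsilon)^2>1-2\varepsilon\ge\operatorname{Tr}\bar Y .$$

So the optimum is below 1, and we end the phase.

The caps of all constraints in a phase, including deleted ones, sum to at most $1+t/\varepsilon$. Each new solve triggered by case 1 follows the deletion of constraints whose caps sum to more than $\varepsilon$. A phase therefore has $O(t/\varepsilon^2)=O(\ell/\varepsilon^3)$ solves.

Each capped program has size $O(N)$ and trace ratio $e^{O(\ell)}$, so a solve takes $\tilde O(\varepsilon^{-7}N)$ time. The total is $\tilde O(\varepsilon^{-11}N)$. The primal and dual outputs are within a factor $1/((1-2\varepsilon)(1-4\varepsilon))$ of each other, and rescaling $\varepsilon$ by a constant finishes the proof. ∎

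## 7 Conclusion

Positive SDPs with any number of constraints can be maintained under restricting updates in almost-linear total time. Under constraint insertions alone, or deletions alone, nearly-linear time suffices.

For general restricting updates, our overhead is subpolynomial, whereas it is polylogarithmic for LPs and for a single constraint. The loss occurs in Lemma 3.6: a level forgets its weights when it is reset, so the budgets of different levels multiply. We do not know how to avoid this. Our results also leave open updates to the cost matrix and updates that increase a constraint matrix.
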